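# Pliable index coding needs log² n transmissions, and beating log² n is NP-hard even when two suffice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every pliable index coding instance with $n$ clients has a code of length $O(\log^2 n)$, and Song and Fragouli showed how to find one in polynomial time. They asked whether the true worst case is $\log n$ or $\log^2 n$. We show that it is $\Theta(\log^2 n)$, and $\Theta(t\log n+\log^2 n)$ when each client wants $t$ messages. The lower bounds are explicit and hold for nonlinear codes over every alphabet.

We also determine the approximability of the problem. It is NP-hard to distinguish instances solved by two XORs from instances on which every code has length $\Omega(\log^2 n)$. The same reduction gives optimal NP-hardness factors of $\Omega(\log^2 n)$ for radio broadcast scheduling and $\Omega(\log n)$ for Unique Coverage.

## 1. Introduction

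Logarithms are to base 2 unless a base is shown.

A *pliable instance* [BF] has a set $E$ of $m$ messages and $n$ clients. Each client has a nonempty *request set* $R\subseteq E$. She knows all messages outside $R$ and wants any one message in $R$. In the $t$-request problem, $|R|\ge t$ and she wants any $t$ messages in $R$. Unless stated otherwise, $t=1$.

Messages take values in a finite alphabet $Q$ of size $q\ge2$. A *code* consists of an arbitrary encoding function on $Q^E$ and a decoder for each client. The code designer chooses which messages of $R$ each client is to receive. The decoder must recover them from the codeword and the messages outside $R$. The *length* of the code is $\log_q$ of the number of codewords. This covers scalar linear, vector linear and nonlinear codes.

### 1.1 Previous results

**Worst-case length.** Brahma and Fragouli [BF] proved an $O(\log^2 n)$ upper bound by a probabilistic argument. Song and Fragouli [SF] gave deterministic polynomial-time algorithms achieving $O(\log^2 n)$, and $O(t\log n+\log^2n)$ for $t$ requests. They proved lower bounds of $\Omega(\log n)$ and $\Omega(t+\log n)$ for linear codes, and posed the gap as an open problem.

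Krishnan, Mathew and Kalyanasundaram [KMK] obtained length $O(\log^2\Gamma)$ when each request set meets at most $\Gamma$ others. For $t$ requests they obtained $O((t+\log\Gamma)\log m)$, with examples on which this is optimal up to a factor $\log t$. Converse techniques for general codes were developed in [LT, OVK, OVSK, SSK]. To our knowledge, no lower bound growing faster than $\log n$ was known for $t=1$, even for binary linear codes.

**Approximation.** The algorithm of [SF] is an $O(\log^2n)$-approximation. The best hardness factor we know of is $\Omega(\log\log n)$. It applies to linear codes over a fixed field and assumes $\mathrm{NP}\not\subseteq\mathrm{BPTIME}(n^{O(\log\log n)})$ [SF0].

### 1.2 New results

We close both gaps up to constant factors.

**Theorem 1.** *For all $n\ge2$ and $t\ge1$ there is an explicit $t$-request instance with at most $n$ clients on which every code, over every alphabet, has length at least*
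$$\max\left\{18\left\lfloor\frac{\log n}{72}\right\rfloor^2,\ \frac t2\log n\right\}.$$
*Hence the worst-case optimal length is $\Theta(t\log n+\log^2n)$, uniformly in $n$ and $t$.*

Since $\Gamma<n$, the bound $O(\log^2\Gamma)$ is also tight. The proof of Theorem 1 tolerates decoding errors. It also covers the "very pliable" codes of [OV], in which the choice of decoded message may depend on the message values. The remaining results use the standard model defined above.

**Theorem 2.** *There is a constant $c>0$ such that it is NP-hard, under deterministic polynomial-time reductions, to distinguish the following two kinds of pliable instances.*

- *Yes: there are sets $S_1,S_2\subseteq E$ such that every request set meets at least one of them in exactly one element. In particular, broadcasting two sums of messages satisfies every client.*
- *No: every code, over every alphabet, has length at least $c\log^2(m+n+1)$.*

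Thus the Song–Fragouli algorithm has the best possible approximation ratio, up to a constant, unless P = NP. The number two is sharp: if one transmission suffices, a code of length $O(\log n)$ can be found efficiently (Proposition 12).

Theorem 2 also settles the approximability of two older problems, which are defined in Section 7. Here $\nu$ denotes the size of the instance.

**Corollary 3.** *There is a constant $c'>0$ such that, unless P = NP, no polynomial-time algorithm approximates*

1. *the shortest radio broadcast schedule within a factor $c'\log^2\nu$, even on graphs of radius two; or*
2. *Unique Coverage within a factor $c'\log\nu$.*

Both factors match known algorithms [CW, DFHS]. For radio broadcast, Elkin and Kortsarz had proved a multiplicative hardness of $\Omega(\log\nu)$ and an additive hardness of $\Omega(\log^2\nu)$, assuming $\mathrm{NP}\not\subseteq\mathrm{BPTIME}(n^{O(\log\log n)})$ [EK1, EK2]. For Unique Coverage, Guruswami and Lee [GL] had proved a factor $\log^{1-\varepsilon}\nu$, assuming NP has no quasipolynomial-time algorithms. A logarithmic factor was known under a hypothesis on balanced bipartite independent sets [DFHS].

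### 1.3 Outline

The proofs have three ingredients.

1. There is a family of only $2^{O(\sqrt k)}$ sets in which one can pass to a subset $k$ times, each time avoiding a point chosen by an opponent (Section 3). This gives the $\log^2 n$ bound.
2. With this family, any code of length below $k$ can be forced to treat designated messages as pure interference. So pliable index coding can simulate ordinary index coding (Section 5).
3. For instances with interference, a product of three low-error PCPs gives a gap of $2$ versus $\log^2$ (Section 6).

The lower bounds of Theorem 1 are self-contained. Theorem 2 uses the Sauer–Shelah lemma and the PCP theorem of [DFKRS].

## 2. Interference and chains

In an *instance with interference*, a client is a pair $(D,I)$ of disjoint sets of messages, with $D\neq\emptyset$. She lacks exactly the messages in $D\cup I$ and must decode a message in $D$. Pliable instances are the case $I=\emptyset$. Ordinary index coding is the case $|D|=1$. We allow repeated clients, since merging them does not change which lengths are achievable.

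Sets $S_1,\dots,S_r$ of messages form an *isolating family* if, for each client $(D,I)$, some $S_i$ contains exactly one element of $D$ and no element of $I$. Give $Q$ an abelian group structure. Sending the sum of the messages in each $S_i$ is then a code of length at most $r$.

A *decoding choice* assigns to each client $(D,I)$ a message in $D$. A *chain of length $k$* for this choice is a sequence of clients whose assigned messages $\mu_1,\dots,\mu_k$ are distinct, and in which the $i$-th client lacks $\mu_j$ for every $j\ge i$. The next lemma is the acyclic subgraph bound of [BBJK].

**Lemma 4.** *A code whose decoding choice has a chain of length $k$ has length at least $k$.*

*Proof.* Fix the values of all messages other than $\mu_1,\dots,\mu_k$. Given the codeword and the values of $\mu_1,\dots,\mu_{i-1}$, we can run the $i$-th client's decoder and obtain $\mu_i$. So the codeword determines all $k$ values, and there are at least $q^k$ codewords. ∎

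## 3. A small family with long nested sequences

**Lemma 5.** *For all integers $B,h\ge1$ there is a family $\mathcal F$ of at most $2^{36B+4h}$ nonempty subsets of a set $\Lambda$ of size $B4^h$ with the following property. A player can name sets $Z_1,\dots,Z_{2Bh}\in\mathcal F$ one at a time, receiving an arbitrary point $z_i\in Z_i$ after naming $Z_i$, so that always*
$$Z_{i+1}\subseteq Z_i\setminus\{z_i\}.$$
*The family can be listed in time $2^{O(B+h)}$.*

*Proof.* Take $4B$ complete 4-ary trees with $h$ levels, drawn side by side, with the roots on level 1. Let $\Lambda$ be the set of their $B4^h$ leaves.

Let $A$ be a nonempty set of nodes, all on the same level $r$. Write $Z(A)$ for the set of leaves descended from $A$. For $i\le r$, let $n_i(A)$ be the number of level-$i$ ancestors of nodes of $A$, where a node counts as its own ancestor. Define
$$\operatorname{ex}(A)=\sum_{i=1}^r\bigl(n_i(A)-1\bigr),\qquad \mathcal F=\{Z(A):\operatorname{ex}(A)\le8B\}.$$

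*Counting.* If $\operatorname{ex}(A)\le 8B$, the ancestors of $A$ form a forest with at most $8B+h$ nodes. This forest determines $A$. Encode it by $4B$ bits saying which roots are present, followed by four bits for each present node, in breadth-first order, saying which of its children are present. Pad with zeros to length $4B+4(8B+h)$. This encoding is injective, which gives the bounds on size and time.

*Three properties of* $\operatorname{ex}$.

(i) Passing to a nonempty subset of $A$ does not increase $\operatorname{ex}$.

(ii) Suppose $A$ is split into nonempty parts $A'$ and $A''$, with $A'$ entirely to the left of $A''$. On each level the two parts have at most one ancestor in common, so $n_i(A')+n_i(A'')\le n_i(A)+1$. Hence
$$\operatorname{ex}(A')+\operatorname{ex}(A'')\le\operatorname{ex}(A).$$

(iii) If $A^+$ is the set of all children of nodes of $A$, then $\operatorname{ex}(A^+)=\operatorname{ex}(A)+4|A|-1$.

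*Strategy.* There are $h$ phases. Phase $r$ starts with a set $A$ on level $r$ such that
$$|A|=4B,\qquad\operatorname{ex}(A)\le8B.\tag{1}$$
In phase 1, $A$ is the set of all roots.

During a phase, the player does the following $2B$ times: name $Z(A)$, receive a leaf, and delete that leaf's ancestor from $A$. By (i), every set named belongs to $\mathcal F$.

At the end of the phase, $2B$ nodes remain. If $r<h$, split them into the leftmost $B$ and the rightmost $B$. By (ii), one half has $\operatorname{ex}\le4B$. By (iii), the set of its $4B$ children satisfies (1). Start the next phase with this set.

The player names $2Bh$ sets. Each lies inside the previous one and omits the last point received. ∎

## 4. Proof of Theorem 1

Consider the following game on a $t$-request instance. A player names request sets $R_1\supsetneq R_2\supsetneq\dots\supsetneq R_r$ one at a time, and decides when to stop. After $R_i$ is named, an opponent replies with a $t$-element set $J_i\subseteq R_i$. With $R_{r+1}=\emptyset$, the player's *score* is
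$$\sum_{i=1}^r|J_i\setminus R_{i+1}|.$$

The next lemma is an adaptive form of the decoding-chain arguments of [LT, OVK].

**Lemma 6.** *Suppose the player can guarantee a score of at least $k$. Consider any encoder with $q^\ell$ codewords. Let each client output $t$ distinct indices in her request set, and guesses for their values, as an arbitrary function of the codeword and her side information. If all guesses of all clients are correct for a fraction $p>0$ of the message vectors, then*
$$\ell\ge k-\log_q(1/p).$$

*Proof.* Fix the player's strategy and an ordering of the messages. Let $b\in Q^E$ be a vector on which all guesses are correct. Play the game with $J_i$ equal to the set of indices that the client with request set $R_i$ outputs on $b$.

Write down the entries of $b$ outside $R_1$. Then, for $i=1,\dots,r$, write down the entries in $(R_i\setminus R_{i+1})\setminus J_i$. This gives at most $m-k$ symbols. Pad the string to length $\lfloor m-k\rfloor$.

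The string and the codeword together determine $b$. Indeed, suppose we know the play up to $R_i$ and the entries of $b$ outside $R_i$. Running that client's decoder gives $J_i$ and the entries in $J_i$. The strategy then gives $R_{i+1}$, and the string supplies the remaining entries in $R_i\setminus R_{i+1}$.

Therefore $pq^m\le q^\ell q^{m-k}$. ∎

It remains to give two instances. The theorem follows by taking the better one and applying Lemma 6 with $p=1$.

**First instance.** Let $B=\lfloor(\log n)/72\rfloor$, which we may assume is positive, and let $h=9B$. Take $\mathcal F$ from Lemma 5. The messages are $\Lambda\times[t]$, and the request sets are $Z\times[t]$ for $Z\in\mathcal F$. There are at most $2^{72B}\le n$ clients.

The player follows Lemma 5, taking $z_i$ to be the first coordinate of an element of $J_i$. Every round scores at least one, so the score is at least $2Bh=18B^2$.

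**Second instance.** This is a $t$-request version of the nested binary trees in [SSK]. Take a complete binary tree with $g=\lfloor\log n\rfloor$ levels, and put $t$ messages at each leaf. Each of the $2^g-1\le n$ nodes is a client, whose request set consists of the messages below it.

The player starts at the root and always moves to a child whose request set contains at most half of $J_i$. Each internal node scores at least $t/2$, and the final leaf scores $t$. The total is at least $t(g+1)/2\ge(t/2)\log n$.

The matching upper bound $O(t\log n+\log^2 n)$ is [SF, Theorem 2]. ∎

## 5. Pliable instances simulate interference

**Theorem 7.** *Let $\mathcal I$ be an instance with interference that has at most $N$ messages and at most $N$ clients, and let $k\ge1$ be an integer. In time $N^{O(1)}2^{O(\sqrt k)}$ one can construct a pliable instance $\mathcal P$ such that, over every alphabet:*

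*(a) a code for $\mathcal I$ gives a code for $\mathcal P$ of no greater length;*

*(b) a code for $\mathcal P$ of length less than $k$ gives a code for $\mathcal I$ of no greater length.*

*Both transformations preserve linearity. Moreover, an isolating family for $\mathcal I$ gives an isolating family for $\mathcal P$ of the same size.*

*Proof.* **Construction.** Let $L$ be the least power of two with $2L^2\ge k$. Apply Lemma 5 with $B=h=L$. Then $|\Lambda|=2^a$, where $a=2L+\log L$. Identify $\Lambda$ with $\{0,1\}^a$, and put
$$M=3(a+\lceil\log N\rceil),\qquad X=\{0,1\}^M.$$
For each $a$-element set $K\subseteq[M]$, let $\pi_K:X\to\Lambda$ be the projection onto the coordinates in $K$. Define
$$\mathcal G=\{\pi_K^{-1}(Z): K\subseteq[M],\ |K|=a,\ Z\in\mathcal F\}.$$

The messages of $\mathcal P$ are the elements of $E\times X$. For each client $u=(D,I)$ of $\mathcal I$, each $G\in\mathcal G$ and each $x\in G$, create a client $(u,x,G)$ with request set
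$$(D\times\{x\})\cup(I\times G).$$
There are at most $N2^{2M+40L}$ clients and $N2^M$ messages. This gives the time bound.

**Proof of (a).** Apply the code for $\mathcal I$ to the sums $b_e=\sum_{y\in X}b_{e,y}$. Client $(u,x,G)$ knows $b_e$ for every $e\notin D\cup I$, so she recovers $b_e$ for some $e\in D$. She knows $b_{e,y}$ for all $y\ne x$, so she obtains $b_{e,x}$.

Similarly, if $S_1,\dots,S_r$ is an isolating family for $\mathcal I$, then $S_1\times X,\dots,S_r\times X$ is one for $\mathcal P$.

**Proof of (b).** Fix a code for $\mathcal P$ of length less than $k$. For a client $u=(D,I)$ of $\mathcal I$, call $x\in X$ *bad for $u$* if, for every $G\in\mathcal G$ containing $x$, the message assigned to $(u,x,G)$ lies in $I\times G$. Let $Y_u$ be the set of points that are bad for $u$.

We claim that $\pi_K(Y_u)\ne\Lambda$ for every $K$. Suppose instead that $\pi_K(Y_u)=\Lambda$, and play the game of Lemma 5 as follows. When $Z_i$ is named, put $G_i=\pi_K^{-1}(Z_i)$. This set contains a bad point $x_i$. So client $(u,x_i,G_i)$ decodes some message $\mu_i=(e_i,y_i)\in I\times G_i$. Reply with $z_i=\pi_K(y_i)$.

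Then $G_{i+1}\subseteq G_i\setminus\{y_i\}$. The messages $\mu_i$ are therefore distinct, and $\mu_j\in I\times G_i$ whenever $j\ge i$. This is a chain of length $2L^2\ge k$, contradicting Lemma 4. The claim follows.

The Sauer–Shelah lemma [Sa, Sh] says that a subset of $\{0,1\}^M$ with no surjective projection onto $a$ coordinates has at most $\sum_{i<a}\binom Mi$ elements. Since $(3/4)^3<1/2$, we get
$$|Y_u|\le\sum_{i<a}\binom Mi\le2^a\sum_{i=0}^M\binom Mi2^{-i}=2^a(3/4)^M|X|<\frac{|X|}N.$$
Hence some $x\in X$ is bad for no client of $\mathcal I$.

To encode $b\in Q^E$, put $b_e$ in position $(e,x)$, put zero in all other positions, and apply the encoder for $\mathcal P$. For each $u=(D,I)$ there is a set $G\ni x$ such that $(u,x,G)$ decodes a message in $D\times\{x\}$. Because $x\in G$, this client lacks all of $(D\cup I)\times\{x\}$. Her side information therefore consists of zeros and of messages known to $u$. So $u$ can run her decoder and recover a message in $D$.

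Both transformations compose the given code with linear maps, so they preserve linearity. ∎

## 6. Proof of Theorem 2

We first prove hardness for instances with interference.

**Proposition 8.** *There is a polynomial-time reduction that maps a 3SAT formula of sufficiently large size $N$ to an instance with interference $\mathcal I$ and an integer $k$, where $\log^2N\le k=O(\log^2N)$, such that:*

- *if the formula is satisfiable, $\mathcal I$ has an isolating family of two sets;*
- *otherwise, every decoding choice for $\mathcal I$ has a chain of length $k$.*

*Proof of Theorem 2 from Proposition 8.* Apply Theorem 7 to $\mathcal I$ and $k$. Since $2^{O(\sqrt k)}=N^{O(1)}$, this takes polynomial time. In particular, the resulting pliable instance $\mathcal P$ has $m+n+1\le N^A$ for a constant $A$.

If the formula is satisfiable, $\mathcal P$ has an isolating family of two sets. Otherwise, Lemma 4 and Theorem 7(b) show that every code for $\mathcal P$ has length at least $k\ge A^{-2}\log^2(m+n+1)$. ∎

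### 6.1 Constraint systems and tests

A *constraint system* $\Phi$ of arity $d$ over an alphabet $\Sigma$ is a list $\mathcal C$ of constraints, each on at most $d$ variables. Its value $\operatorname{val}(\Phi)$ is the largest fraction of constraints satisfied by one assignment. We use the following theorem of Dinur, Fischer, Kindler, Raz and Safra, in the form restated in [DHK, §1].

**Theorem 9** [DFKRS]. *For every $\beta\in(0,1)$ there are a constant $d$ and a polynomial-time reduction with the following property. It maps a 3SAT formula of size $N$ to a constraint system of arity $d$ over an alphabet of size $2^{O(\log^\beta N)}$. The value is $1$ if the formula is satisfiable, and at most $2^{-\log^\beta N}$ otherwise.*

Let $\delta\le 1/2$ be a power of $1/2$. We need a list $\mathcal H$ of subsets of $\Sigma$ such that, for uniformly random $H\in\mathcal H$, the events $a\in H$ (for $a\in\Sigma$) have probability $\delta$ and are pairwise independent. We use the standard construction. Embed $\Sigma$ in the smallest field $\mathbb F$ of characteristic two with $|\mathbb F|\ge\max(|\Sigma|,1/\delta)$. Fix $W\subseteq\mathbb F$ of size $\delta|\mathbb F|$, and list the sets $\{a\in\Sigma:ya+z\in W\}$ for $y,z\in\mathbb F$. All lists are counted with multiplicity.

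A *test* is a pair $\tau=(C,H)$ in $\mathcal T=\mathcal C\times\mathcal H$. An *answer* to $\tau$ is an assignment to the variables of $C$ that satisfies $C$.

Let $\alpha$ be an answer to any test. We say that a test $(C,H)$ *catches* $\alpha$ if some variable $w$ of $C$ is assigned by $\alpha$ and has $\alpha(w)\in H$.

**Lemma 10.** *Let $0<\eta\le1$, let $s\ge1$ be an integer, and put*
$$\rho=\frac{\eta}{2d}\left(\frac\delta2\right)^s,\qquad\theta=\frac{\delta\rho^2}8.$$
*Suppose $\operatorname{val}(\Phi)\le\eta\theta^d/2$. Let $P\subseteq\mathcal T$ have density at least $\eta$, and fix an answer $\alpha_\tau$ to each $\tau\in P$. Then there are $\tau_1,\dots,\tau_s\in P$ such that $\tau_i$ catches $\alpha_{\tau_j}$ whenever $i<j$.*

*Proof.* **Step 1: a variable on which many answers are spread out.** For a variable $w$ that occurs in $\Phi$, let $\mathcal T_w$ be the set of tests whose constraint contains $w$. Call $a\in\Sigma$ *heavy for $w$* if more than $\theta|\mathcal T_w|$ tests $\tau\in P\cap\mathcal T_w$ have $\alpha_\tau(w)=a$. Each variable has at most $1/\theta$ heavy values.

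Let $P_0$ consist of the tests in $P$ whose answers use only heavy values. Independently give each variable a uniformly random heavy value, or an arbitrary value if it has none. Every constraint that occurs in $P_0$ is satisfied with probability at least $\theta^d$. Such constraints form at least a $|P_0|/|\mathcal T|$ fraction of $\mathcal C$. Therefore
$$|P_0|/|\mathcal T|\le\theta^{-d}\operatorname{val}(\Phi)\le\eta/2.$$

Let $P_w$ be the set of $\tau\in P\cap\mathcal T_w$ for which $\alpha_\tau(w)$ is not heavy for $w$. Then
$$\sum_w|P_w|\ge\frac\eta2|\mathcal T|,\qquad\sum_w|\mathcal T_w|\le d|\mathcal T|.$$
So we can fix a variable $w$ with $|P_w|\ge\frac\eta{2d}|\mathcal T_w|>0$.

**Step 2: choosing the tests.** From now on, densities are taken in $\mathcal T_w$. Put $U_0=P_w$. For $i=1,\dots,s$ we will choose $\tau_i=(C_i,H_i)\in U_{i-1}$ so that
$$U_i=\{\tau\in U_{i-1}:\alpha_\tau(w)\in H_i\}$$
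has density at least $\frac\eta{2d}(\delta/2)^i$.

Suppose $U_{i-1}$ has been constructed, and let $p\ge\rho$ be its density. Let $p_a$ be the density of $\{\tau\in U_{i-1}:\alpha_\tau(w)=a\}$. Then $\sum_ap_a=p$. Also $p_a\le\theta$ for every $a$, since $U_{i-1}\subseteq P_w$.

For random $H\in\mathcal H$, the sum $f(H)=\sum_{a\in H}p_a$ has mean $\delta p$ and variance at most $\delta\sum_ap_a^2\le\delta\theta p$. By Chebyshev's inequality,
$$\Pr\bigl[f(H)<\delta p/2\bigr]\le\frac{4\theta}{\delta p}=\frac{\rho^2}{2p}\le\frac p2.$$
The second coordinate of a uniformly random test in $\mathcal T_w$ is uniform in $\mathcal H$. Since $U_{i-1}$ has density $p$, it contains a test $(C_i,H_i)$ with $f(H_i)\ge\delta p/2$. Take this test as $\tau_i$. The density of $U_i$ is $f(H_i)$, as required.

If $i<j$, then $\tau_j\in U_{j-1}\subseteq U_i$, so $\alpha_{\tau_j}(w)\in H_i$. Since $w$ is a variable of $C_i$, the test $\tau_i$ catches $\alpha_{\tau_j}$. ∎

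With the systems of Theorem 9, Lemma 10 only gives sequences shorter than $\log N$. To reach $\log^2N$, we combine three systems in a lexicographic product. Each system has value much smaller than the reciprocal of the previous system's alphabet size.

### 6.2 The instance

Put $\lambda=\log N$. Apply Theorem 9 to the given formula with
$$\beta_1=0.7,\qquad\beta_2=0.8,\qquad\beta_3=0.9.$$
This gives systems $\Phi_r$ over alphabets $\Sigma_r$, for $r=1,2,3$. Let the constant $d$ bound all three arities. Set
$$s=\lceil\lambda^{2/3}\rceil,\qquad k=s^3,$$
and let $\delta$ be the largest power of $1/2$ that is at most $1/(8dk)$. Let $\mathcal T_r$ be the set of tests of $\Phi_r$.

If some constraint has no satisfying assignment, then the formula is unsatisfiable. In that case, output $k$ messages and the $k$ clients $(\{e\},E\setminus\{e\})$, which form a chain. From now on, assume that every test has an answer.

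**Clients** are triples $v=(\tau_1,\tau_2,\tau_3)\in\mathcal T_1\times\mathcal T_2\times\mathcal T_3$. Write $\tau_r=(C_r(v),H_r(v))$.

**Messages** are pairs $(v,\alpha)$, where $v$ is a client, $\alpha=(\alpha_1,\alpha_2,\alpha_3)$, and $\alpha_r$ is an answer to the $r$-th test of $v$. The message is *red* if, for some $r$, one of the values assigned by $\alpha_r$ lies in $H_r(v)$. Otherwise it is *blue*.

**The demand set** $D_u$ of a client $u$ consists of all messages of the form $(u,\alpha)$.

**The interference set** $I_u$ consists of the messages $(v,\alpha)$ that satisfy one of two conditions:

- **(B)** $(v,\alpha)$ is blue and, for some $r$, the $r$-th test of $u$ catches $\alpha_r$.
- **(R)** $(v,\alpha)$ is red, $u$ and $v$ have the same three constraints, and $(u,\alpha)$ is blue.

If $v=u$, either condition would make one message both red and blue. Hence $D_u\cap I_u=\emptyset$.

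The alphabets and the lists of subsets have size $N^{o(1)}$, and $d$ is constant. So the construction takes polynomial time.

### 6.3 Satisfiable formulas

Fix a satisfying assignment $\sigma_r$ of each $\Phi_r$. Call a message $(v,\alpha)$ *honest* if each $\alpha_r$ is a restriction of $\sigma_r$. Every set $D_u$ contains exactly one honest message, which we call the honest message of $u$.

Let $S_1$ be the set of honest blue messages and $S_2$ the set of honest red messages. To show that these form an isolating family, we check that $I_u$ contains no honest message with the same colour as the honest message of $u$.

- Suppose $I_u$ contains an honest blue message. By (B), some variable $w$ of some $C_r(u)$ has $\sigma_r(w)\in H_r(u)$. So the honest message of $u$ is red.
- Suppose $I_u$ contains an honest red message $(v,\alpha)$. By (R), $u$ and $v$ have the same constraints, so $(u,\alpha)$ is the honest message of $u$. By (R) again, it is blue.

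This proves the first assertion of Proposition 8.

### 6.4 Unsatisfiable formulas

Fix any decoding choice, and let $\mu(v)=(v,\alpha(v))$ be the message assigned to $v$. It suffices to find clients $v_1,\dots,v_k$ such that
$$\mu(v_j)\in I_{v_i}\qquad\text{whenever }i<j.\tag{2}$$
These messages are automatically distinct, because $\mu(v_i)\in D_{v_i}$ and $D_{v_i}\cap I_{v_i}=\emptyset$. So (2) gives a chain of length $k$.

**Case 1: at least half of the clients are assigned red messages.**

By averaging, there is a triple of constraints such that, in the set $V$ of all clients with these constraints, at least half are assigned red messages. For a fixed triple $\alpha$ of answers, a union bound shows that $(u,\alpha)$ is red for at most a $3d\delta$ fraction of the clients $u\in V$.

Choose $v_k,v_{k-1},\dots,v_1\in V$ in this order. Since $3dk\delta<1/2$, at each step there is a client $v_i\in V$ such that $\mu(v_i)$ is red and $(v_i,\alpha(v_j))$ is blue for every $j>i$. Condition (R) gives (2).

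**Case 2: at least half of the clients are assigned blue messages.**

Say that a client $u$ *catches* a client $v$ if, for some $r$, the $r$-th test of $u$ catches $\alpha_r(v)$. Define
$$\eta_1=\frac12,\qquad\eta_{r+1}=\frac{\eta_r}{2|\Sigma_r|^d}\quad(r=1,2,3).$$

We first check that Lemma 10 applies to $\Phi_r$ with $\eta=\eta_r/2$. For these parameters,
$$\log\frac{2}{\eta\theta^d}=O\left(\log\frac1{\eta_r}+s\log\frac1\delta\right).$$
The second term is $O(\lambda^{2/3}\log\lambda)$. For $r=1,2,3$, the first term is $O(1)$, $O(\lambda^{0.7})$ and $O(\lambda^{0.8})$ respectively. In each case the total is $o(\lambda^{\beta_r})$. Since $\operatorname{val}(\Phi_r)\le2^{-\lambda^{\beta_r}}$, the hypothesis of Lemma 10 holds for large $N$.

**Claim.** *Let $1\le r\le4$. Fix the first $r-1$ tests, and let $V$ be a set of density at least $\eta_r$ among the clients that begin with these tests. Then $V$ contains a sequence of $s^{4-r}$ clients, each of which catches all later ones.*

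*Proof.* We use downward induction on $r$. For $r=4$, the set $V$ is nonempty, and one client suffices.

Let $r\le3$. For $\tau\in\mathcal T_r$, let $V_\tau$ be the set of clients in $V$ whose $r$-th test is $\tau$. Measure its density among all clients with the same first $r$ tests. Let $P$ be the set of $\tau$ for which this density is at least $\eta_r/2$. By averaging, $P$ has density at least $\eta_r/2$ in $\mathcal T_r$.

A test in $\mathcal T_r$ has at most $|\Sigma_r|^d$ answers. So each $\tau\in P$ has an answer $\alpha_\tau$ for which
$$V'_\tau=\{v\in V_\tau:\alpha_r(v)=\alpha_\tau\}$$
has density at least $\eta_{r+1}$.

Lemma 10 gives $\tau_1,\dots,\tau_s\in P$ such that $\tau_i$ catches $\alpha_{\tau_j}$ for $i<j$. Thus, for $i<j$, every client in $V'_{\tau_i}$ catches every client in $V'_{\tau_j}$. By induction, each $V'_{\tau_i}$ contains a sequence of $s^{3-r}$ clients, each catching all later ones. Concatenating these $s$ sequences proves the claim. ∎

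Apply the claim with $r=1$ to the set of clients that are assigned blue messages. We obtain $s^3=k$ such clients, each catching all later ones. Condition (B) gives (2).

This completes the proofs of Proposition 8 and Theorem 2. ∎

## 7. Consequences

### 7.1 Radio broadcast and Unique Coverage

In *radio broadcast*, a source vertex of a graph on $\nu$ vertices holds a message. In each round, a set of informed vertices transmits. An uninformed vertex becomes informed if exactly one of its neighbours transmits. The goal is to inform all vertices in the fewest rounds.

In *Unique Coverage*, we are given a set system. The goal is to choose a set of points that meets as many of the sets as possible in exactly one point. Here $\nu$ is the number of points plus the number of sets.

*Proof of Corollary 3.* (1) Take an instance from Theorem 2. Build a graph with a source, a vertex for each message and a vertex for each client. Join the source to every message, and join each client to the messages in her request set. The graph has radius at most two, and $\nu=m+n+1$.

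In the Yes case three rounds suffice: the source transmits, then $S_1$, then $S_2$. In any schedule, the sets of message vertices that transmit in the various rounds form an isolating family. So in the No case every schedule has at least $c\log^2\nu$ rounds.

(2) Suppose Unique Coverage has a polynomial-time algorithm with ratio $\gamma=c'\log\nu$ on instances of size at most $\nu$, for all large $\nu$. Take an instance from Theorem 2, with $\nu=m+n$. Run the algorithm on the request sets, delete the sets that are met exactly once, and repeat.

In the Yes case, one of $S_1,S_2$ meets at least half of the remaining sets exactly once. So each iteration deletes at least a $1/(2\gamma)$ fraction of them. After at most $2\gamma\ln n+1$ iterations, the chosen sets form an isolating family. If $c'$ is small enough and $\nu$ is large, this family has fewer than $c\log^2\nu$ sets, which is impossible in the No case. The procedure therefore distinguishes the two cases. ∎

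Alon, Bar-Noy, Linial and Peleg [ABLP] proved by the probabilistic method that some radius-two networks need $\Omega(\log^2\nu)$ rounds. Applying the graph construction above to the first instance of Section 4, with $t=1$, gives an explicit such network.

### 7.2 Nonlinear codes can be far shorter than linear codes

**Corollary 11.** *For every $\varepsilon>0$ and all large $n$, there is a pliable instance with at most $n$ clients and one-bit messages that has a code of length at most $\log^\varepsilon n$, while every $\mathbb F_2$-linear code has length at least $\log^{2-\varepsilon}n$.*

*Proof.* Lubetzky and Stav [LS] proved the following. For every $\varepsilon'>0$ and all large $k$, there is an index coding instance with $k$ one-bit messages and $k$ clients that has a code of length at most $k^{\varepsilon'}$, while every $\mathbb F_2$-linear code has length at least $k^{1-\varepsilon'}$.

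Take $\varepsilon'=\varepsilon/3$ and $k=\lfloor c_0\log^2n\rfloor$, and apply Theorem 7 with $N=k$. If the constant $c_0>0$ is small enough, the resulting instance has at most $n$ clients. Part (a) gives the upper bound, and part (b) gives the lower bound. ∎

### 7.3 Two is the smallest hard length

**Proposition 12.** *If a pliable instance has a code of length less than $2$, then an isolating family of size $O(\log n)$ can be found in deterministic polynomial time.*

*Proof.* Let $S$ be the set of messages that the code assigns to clients. If a request set contained an element of $S$ other than its own assigned message, there would be a chain of length two. By Lemma 4, $S$ therefore meets every request set exactly once.

We now use LP rounding, as in [GT]. The system $x\in[0,1]^E$, with $\sum_{e\in R}x_e=1$ for every request set $R$, is feasible. Find a solution, and choose each message $e$ independently with probability $x_e/2$. Each $R$ is met exactly once with probability
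$$\sum_{e\in R}\frac{x_e}2\prod_{e'\in R\setminus\{e\}}\left(1-\frac{x_{e'}}2\right)\ge\frac14.$$
The method of conditional expectations finds a set that meets at least a quarter of the remaining request sets exactly once. Repeat this $O(\log n)$ times. ∎
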